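\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{claim}[dfn]{Claim}

\renewcommand{\subset}{\subseteq}
\newcommand{\power}{\wp}
\newcommand{\uphar}{\mathbin{\upharpoonright}}
\newcommand{\cat}{{}^{\frown}}
\newcommand{\CM}{\mathsf{CM}}
\newcommand{\Ch}{\mathsf{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Col}{\mathrm{Col}}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ord}{Ord}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\ran}{ran}

\title{Determinacy in the Chang model from infinitely many Woodin cardinals and an extender above}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Infinitely many Woodin cardinals with a $(\kappa+\omega+1)$-strong cardinal $\kappa$ above them imply $\mathsf{AD}^+$ in the Chang model, and $\kappa+\omega+1$ cannot be lowered to $\kappa+\omega$.
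If this hypothesis has a model with a universally Baire iteration strategy, then the theory of the Chang model contains $\mathsf{AD}^+$ and is invariant under all set forcing.
\end{abstract}

\maketitle

\section{Introduction}

Chang \cite{Chang} enlarged $L$ by adding to it every countable sequence of ordinals.
This paper is about the large cardinals needed to prove determinacy in the resulting model.

\begin{dfn}
We write $\CM=\bigcup_{\alpha\in\ord}L({}^{\omega}\alpha)$ for the Chang model.
A cardinal $\kappa$ is $\alpha$-strong if it is the critical point of an elementary embedding $j\colon V\to N$ with $N$ transitive and $V_\alpha\subset N$.
\end{dfn}

Woodin proved from a proper class of Woodin limits of Woodin cardinals that $\CM\models\mathsf{AD}^+$ and that the theory of $\CM$ is generically invariant.\footnote{See \cite{DetGen} for the first result and \cite[Chapter 3]{Tower} for the second.}
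Gappo and Sargsyan \cite{GS} obtained $\CM\models\mathsf{AD}^+$ in all set generic extensions from an excellent least branch hod pair that has a Woodin limit of Woodin cardinals and a universally Baire strategy.
They asked whether their hypothesis also gives generic invariance.
Steel extended their method to the Chang model with club filters, starting from a hod mouse with a measurable Woodin cardinal.\footnote{See the introduction of \cite{GMS} for an account of this and of related work.}

The work of Mitchell \cite{Mitchell} points to much weaker hypotheses.
He constructed a sharp for $\CM$ from a mouse over the reals with an extender of length $\kappa^{+\omega_1}$, where $\kappa$ is the critical point.
He also showed that length $\kappa^{+\omega+1}$ is necessary, and left open where between these bounds the right length lies.

We show that an extender of the smaller length already controls $\CM$, and that this is exactly the degree of strength needed above infinitely many Woodin cardinals for determinacy.
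Our main result combines Theorems \ref{main} and \ref{optimal}.

\begin{thm}\label{intro}
Suppose that $\lambda$ is a limit of Woodin cardinals and that some $\kappa>\lambda$ is $(\kappa+\omega+1)$-strong.
Then
\begin{itemize}
\item $\CM\models\mathsf{AD}^+$,
\item every set of reals in $\CM$ is ${<}\lambda$-universally Baire, and
\item no forcing in $V_\lambda$ changes the theory of $\CM$ with real parameters.
\end{itemize}
With $\kappa+\omega$ in place of $\kappa+\omega+1$, the hypothesis, if consistent, does not imply $\CM\models\mathsf{AD}$.
\end{thm}

In particular, $\omega+1$ Woodin cardinals suffice.
In Theorem \ref{iterable} we show that any countable model of the hypothesis of Theorem \ref{intro} with a universally Baire iteration strategy gives $\CM\models\mathsf{AD}^+$ in all set generic extensions, together with generic invariance.
This removes both the hod pair and the Woodin limit of Woodin cardinals from the theorem of Gappo and Sargsyan, and answers their question.

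The new ingredient is Theorem \ref{reflection}: a countably closed model with a $(\kappa+\omega+1)$-strong cardinal $\kappa$ contains an elementary submodel of $\CM$.
Its proof uses neither forcing nor fine structure.
The plan of iterating an extender through the ordinals and working with suitable countable sets of indices is Mitchell's.
The idea of replacing a generator of a long extender by one of the same $n$-type in a shorter extender, with $n$ tending to infinity, comes from Gitik's forcing \cite{Gitik}, on which Mitchell's proof is based.
We also use forms of Kunen's lemmas \cite{Kunen} on fixed points and on commuting ultrapowers.

The passage from Theorem \ref{reflection} to determinacy follows Woodin's argument for $\R^{\#}$.
Mitchell already remarked in \cite[Section 1.1]{Mitchell} that this argument stabilizes the theory of his sharp under a proper class of Woodin cardinals.

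\section{Elementary reflection of the Chang model}

We stratify $\CM$ as follows.
Let $\Ch_0=\emptyset$ and take unions at limits.
Let $\Ch_{\gamma+1}$ consist of the subsets of $\Ch_\gamma$ definable over $(\Ch_\gamma,\in)$ by an $\mathcal{L}_{\omega_1\omega}$-formula with countably many parameters.
The union of the $\Ch_\gamma$ is the least countably closed inner model of $\mathsf{ZF}$, so it is $\CM$.
We write $\mathsf{ZFC}^*$ for a finite fragment of $\mathsf{ZFC}$ that suffices for the definitions and lemmas of this section.

\begin{thm}\label{reflection}
Let $M$ be a transitive model of $\mathsf{ZFC}^*$ with ${}^{\omega}M\subset M$.
Suppose that $\kappa$ is $(\kappa+\omega+1)$-strong in $M$.
Then $\Ch_\kappa\prec\CM$.
\end{thm}

We will show that certain maps between short iterates of $M$ preserve truth in the $\Ch$-hierarchy, and then pass to long iterates by a direct limit.
We first say what it means for a map on ordinals to preserve truth.

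A \emph{name of level $\gamma$} is a pair $(\gamma,\psi(v))$, where $\psi$ is an $\mathcal{L}_{\omega_1\omega}$-formula whose parameters are names of level ${<}\gamma$.
It denotes $\{v\in\Ch_\gamma\mid\Ch_\gamma\models\psi(v)\}$.
Every element of $\Ch_\alpha$ has a name of level ${<}\alpha$.
The \emph{support} of a name is the countable set of levels occurring hereditarily in it.
An order preserving map $h$ on a set of ordinals acts on names supported in $\dom h$, and on sentences about them, by moving the levels.

\begin{dfn}
An order preserving map $h$ from ordinals to ordinals is \emph{correct} if
\[
\Ch_\alpha\models\phi\iff\Ch_{h(\alpha)}\models h\phi
\]
whenever $\alpha\in\dom h$ and $\phi$ is an $\mathcal{L}_{\omega_1\omega}$-sentence about names of level ${<}\alpha$ supported in $\dom h$.
For $s,s'\in{}^{\omega}\ord$, we write $s\simeq s'$ if $s(n)\mapsto s'(n)$ is a well-defined correct map.
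For order preserving $h,h'$ with the same domain, we write $h\approx h'$ if $h'\circ h^{-1}$ is correct.
\end{dfn}

A map is correct if and only if its countable restrictions are.
Countably closed transitive models of $\mathsf{ZFC}^*$ compute the $\Ch$-hierarchy and the equivalence relation $\simeq$ correctly.
Hence an elementary embedding between two such models is correct on the ordinals.

\begin{lem}\label{backforth}
Let $R$ be a class of countable order preserving maps on ordinals such that for every $h\in R$,
\begin{enumerate}
\item for every countable $y\subset\sup\dom h$, there is $h'\in R$ with $\dom h\cup y\subset\dom h'$ and $h'\uphar\dom h\approx h$, and
\item there is $h^*\approx h$ such that for every countable $y\subset\sup\ran h^*$, there is $h'\in R$ with $h^*\subset h'$ and $y\subset\ran h'$.
\end{enumerate}
Then every $h\in R$ is correct.
\end{lem}
\begin{proof}
We argue by induction on $\alpha$ and then on $\phi$, for all $h\in R$ simultaneously.
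Let $\tau_0,\tau_1$ be names and let $\gamma<\alpha$ be the larger of their levels.
Let $\psi_i(v)$ be the formula in $\tau_i$ if $\tau_i$ has level $\gamma$, and $v\in\tau_i$ otherwise.
Then $\tau_0=\tau_1$ and $\tau_0\in\tau_1$ hold if and only if $\Ch_\gamma$ satisfies, respectively,
\[
\forall v\,(\psi_0(v)\leftrightarrow\psi_1(v))\quad\text{and}\quad
\exists w\,(\psi_1(w)\land\forall v\,(v\in w\leftrightarrow\psi_0(v))).
\]
This reduction commutes with $h$, so the atomic case follows from the induction hypothesis at $\gamma$.
Negations and countable conjunctions are immediate.

Suppose that $\Ch_\alpha\models\exists v\,\phi(v)$.
Apply (1) to the support of a name for a witness.
By induction $\Ch_{h'(\alpha)}\models h'(\exists v\,\phi)$, and we may replace $h'$ by $h$ because $h'\uphar\dom h\approx h$.
Conversely, suppose that $\Ch_{h(\alpha)}\models h(\exists v\,\phi)$.
Then $\Ch_{h^*(\alpha)}\models h^*(\exists v\,\phi)$.
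By (2), some witness has a name of the form $h'\tau$ with $h^*\subset h'\in R$ and $\tau$ of level ${<}\alpha$.
By induction, $\Ch_\alpha\models\phi(\tau)$.
\end{proof}

\begin{cor}\label{dirlim}
Consider a countably directed system of correct maps between ordinals, or between copies of $\ord$, and identify its direct limit with an initial segment of $\ord$.
Then the maps into the direct limit are correct.
\end{cor}
\begin{proof}
Let $R$ consist of the countable restrictions of the inverses of these maps.
Clause (1) of Lemma \ref{backforth} holds by countable directedness and correctness of the system.
Clause (2) holds with $h^*=h$.
\end{proof}

From now until the proof of Theorem \ref{reflection}, $\kappa$ is $(\kappa+\omega+1)$-strong in $V$.
We call an elementary $k\colon V\to N_k$ \emph{closed} if $k\uphar V_\kappa=\id$, $N_k$ is transitive and closed under $\kappa$-sequences, and
\[
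N_k=\{k(f)(a)\mid f\colon V_\kappa\to V,\ a\in k(V_\kappa)\}.
\]
The identity is allowed.
We identify $k$ with its code $k\uphar V_{\kappa+1}$.
The elements $a$ of $k(V_\kappa)$ are its \emph{seeds}, and the \emph{measure of $a$} is $\{A\subset V_\kappa\mid a\in k(A)\}$.

Fix a closed $j\colon V\to N$ with critical point $\kappa$ and $V_{\kappa+\omega+1}\subset N$.
To obtain it, restrict a witness to the strength of $\kappa$ to the seeds in $V_{\kappa+\omega+1}$; any $\kappa$ of these are coded by a single one.
Put $D=j(V_\kappa)$.
Then $D$ is closed under $\kappa$-sequences and contains every set of hereditary size less than $|V_{\kappa+\omega}|$.

An \emph{iteration} is a sequence $\langle k_\nu\mid\nu<\theta\rangle$ of closed embeddings, called its \emph{factors}, with $\theta<\kappa$.
It determines the usual linear iteration $\langle M_\nu,i_{\nu\nu'}\mid\nu\leq\nu'\leq\theta\rangle$ of $V$, in which $i_{\nu,\nu+1}=i_{0\nu}(k_\nu)$.
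Like all internal linear iterations, it is well-founded.
A \emph{marked iteration} is a sequence $p=\langle(k_\nu,a_\nu)\mid\nu<\theta\rangle$ in which each $a_\nu$ is a seed of $k_\nu$.
We write $i_p=i_{0\theta}$.
Since lengths are below $\kappa$, we have $i_{p\cat q}=i_p\circ i_q$.

A \emph{term} $t$ consists of a finite \emph{support} $\nu_1<\dots<\nu_n<\theta$ and a function $f\colon V_\kappa^n\to\ord$.
Its \emph{value} in $p$ is
\begin{equation}\label{value}
t[p]=i_p(f)\bigl(i_{0\nu_1}(a_{\nu_1}),\dots,i_{0\nu_n}(a_{\nu_n})\bigr).
\end{equation}
We denote a term by its function when the support is clear.
An \emph{instance} is a term together with a choice of seeds on its support.

\begin{lem}\label{basic}
Consider an iteration with last model $M_\theta$.
\begin{enumerate}
\item Every element of $M_\theta$ has the form \eqref{value} for some $f\colon V_\kappa^n\to V$, some support and some seeds.
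Two instances are compared by the product of the measures of the seeds involved, and the value of an instance is its rank in the resulting prewellordering.
\item For marked iterations $p$ and $q$ and a term $f(\vec x,\vec z)$ for $p\cat q$, where $\vec x$ lists the variables belonging to $p$,
\[
f[p\cat q]=\bigl(\vec x\mapsto f(\vec x,\cdot)[q]\bigr)[p].
\]
\item If a marked iteration $r$ and a term $t$ for it belong to $M_\theta$, then $M_\theta$ computes the rank $t[r]$ correctly.
\end{enumerate}
\end{lem}
\begin{proof}
We prove the first part of (1) by induction, the limit case being clear.
An element of $M_{\nu+1}=i_{0\nu}(N_{k_\nu})\subset M_\nu$ has the form $i_{0\nu}(g)(\vec c)$, where $\vec c$ lists images of earlier seeds and $g\colon V_\kappa^n\to N_{k_\nu}$.
By closure, $g=k_\nu(f)(a)$ for some $f$ and $a$.
So the element is $i_{0,\nu+1}(f)(i_{0\nu}(a))(\vec c)$.
The rest of (1) is \L o\'s's theorem.
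Clause (2) holds because $i_{p\cat q}=i_p\circ i_q$ and $i_q\uphar V_\kappa=\id$.

For (3), note that $V_{\kappa+1}\subset M_\theta$.
So it suffices to show that any $g\colon V_\kappa^n\to\ord$ agrees with a function in $M_\theta$ modulo any given $\kappa$-complete ultrafilter.
As $\theta<\kappa$, we may assume that all values of $g$ are represented in $M_\theta$ with the same support, which we take to avoid identity factors.
By closure, we may also use the same seeds.
Thus $g(x)=i_{0\theta}(f_x)(\vec c)=i_{0\theta}(\langle f_y\mid y\in V_\kappa^n\rangle)(x)(\vec c)$, and $g\in M_\theta$.
\end{proof}

If a seed $a$ is replaced by a pair $\langle a,c\rangle$, or by a sequence of length ${<}\kappa$ in which $a$ occurs, then every term can be rewritten with a projection so that it keeps its value.
We do this tacitly.

\begin{dfn}
For marked iterations $p,q$ of the same length, we write $p\equiv q$ if $\vec t\,[p]\simeq\vec t\,[q]$ for every $\omega$-sequence $\vec t$ of terms.
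We call $p$ \emph{transparent} if $q\equiv q'$ always implies $p\cat q\equiv p\cat q'$.
\end{dfn}

\begin{lem}\label{transparent}
\leavevmode
\begin{enumerate}
\item If $p\equiv p'$, then $p\cat q\equiv p'\cat q$.
\item The transparent marked iterations include those of length $1$, and are closed under $\equiv$ and under concatenation.
\item If $r\in D$ is a marked iteration and $a\in D$, then $r\cat(j,a)$ is transparent.
\end{enumerate}
\end{lem}
\begin{proof}
Clause (1) follows from Lemma \ref{basic}(2), and it gives the closure under $\equiv$ in (2).
Closure under concatenation is trivial.
Now let $q\equiv q'$.
By Lemma \ref{basic}(2), $\vec t\,[(k,a)\cat q]=k(G)(a)$ and $\vec t\,[(k,a)\cat q']=k(G')(a)$, where $G(x)\simeq G'(x)$ for all $x\in V_\kappa$.
As $N_k$ is countably closed, $k(G)(a)\simeq k(G')(a)$.
This proves (2).

For (3), let $f(\vec x,y,\vec z)$ be a term for $r\cat(j,a)\cat q$.
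In $N$, define a term $f^*$ for $j(q)$ by
\[
f^*(\vec z)=\bigl(\vec x\mapsto j(f)(\vec x,a,\vec z)\bigr)[r],
\]
where $\vec x$ ranges over $V_\kappa$ and $\vec z$ over $D$.
The embedding $j(i_q)$ fixes $r$, $a$ and $\kappa$, and its target is the last model of $(j,a)\cat q$.
So $f^*[j(q)]^N$ is the value of $\vec x\mapsto f(\vec x,\cdot,\cdot)[(j,a)\cat q]$ in $r$, as computed in that model.
By Lemma \ref{basic}, it equals $f[r\cat(j,a)\cat q]$.
The same holds for $q'$, with the same $f^*$.
Since $N$ is countably closed and satisfies $j(q)\equiv j(q')$, (3) follows.
\end{proof}

The next lemma says that an unused copy of $j$ absorbs any iteration from $D$ placed just before it.

\begin{lem}\label{absorb}
Let $p$ be a marked iteration of length $\theta$ and let $[\alpha_n,\beta_n]$, for $n<\ell\leq\omega$, be pairwise disjoint subintervals of $\theta$.
Suppose that $p\uphar[\alpha_n,\beta_n)\in D$ and that the factor at $\beta_n$ is $j$, for each $n$.
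Let $t$ be a term whose support avoids all $[\alpha_n,\beta_n]$.
Then the value of $t$ does not change when the factors on all $[\alpha_n,\beta_n)$ are replaced by the identity.
\end{lem}
\begin{proof}
We start with a version of Kunen's fixed point lemma.

\begin{claim}\label{fixed}
If $r\in D$ is a marked iteration, then $i_r(j(\alpha))=j(\alpha)$ for all ordinals $\alpha$.
\end{claim}
\begin{proof}
We show by induction on $\alpha$ that there is $\mu<\kappa$ such that $\alpha$ is fixed by the ultrapower map of every extender in $V_\kappa$ with critical point above $\mu$.
We may assume that the ultrapower map $i_F$ of some $F\in V_\kappa$ moves $\alpha$.
Then $\alpha=i_F(g)(b)$ for some $b\in V_\kappa$ and some $g$ with $\dom g\in V_\kappa$ and $\ran g\subset\alpha$.
Choose $\mu$ that works for all values of $g$ and satisfies $F,b,\dom g\in V_\mu$.
If $k$ is the ultrapower map of an extender in $V_\kappa$ with critical point above $\mu$, then $k$ fixes $F$, $b$ and $g$.
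So $k(\alpha)$ is represented by $(b,g)$ in the ultrapower of an inner model by $F$, and hence $k(\alpha)\leq\alpha$.

By elementarity, in $N$ every extender in $D$ with critical point at least $\kappa$ fixes $j(\alpha)$.
The extender of $i_r$ belongs to $D$.
Since $N$ is closed under $\kappa$-sequences, its ultrapower map in $N$ agrees with $i_r$ on the ordinals.
\end{proof}

For $S\subset\ell$, keep the factors on $[\alpha_n,\beta_n)$ if $n\in S$ and replace them by the identity otherwise.
Let $v_S$ be the value function of the resulting iteration.
For an instance $\tau$ of the original iteration, let $S(\tau)$ be the finite set of $n$ such that the support of $\tau$ meets $[\alpha_n,\beta_n]$.
If $S\supseteq S(\tau)$ and $n\notin S$, then $v_{S\cup\{n\}}(\tau)=v_S(\tau)$.
Indeed, by Lemma \ref{basic}(2), the block $[\alpha_n,\beta_n]$ enters the computation only through its action on the ordinals, which is the same in both cases by Claim \ref{fixed}.

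Thus $v(\tau):=v_{S(\tau)}(\tau)$ equals $v_S(\tau)$ for all finite $S\supseteq S(\tau)$.
Comparing two instances at a common finite $S$, we see that $v$ preserves the prewellordering of instances.
Since $v_\ell$ is its rank function, $v_\ell(\tau)\leq v(\tau)$.
Also $v(\tau)\leq v_\ell(\tau)$, because $v_{S(\tau)}$ is the rank function of a suborder.
So $v_\ell=v$, and the lemma is the case $S(\tau)=\emptyset$.
\end{proof}

To apply this we need approximations to $j$ that belong to $D$.
A \emph{hull} is a set $X$ with $V_\kappa\subset X\subset D$ that is closed under sequences of length ${\leq}\kappa$ and under $j(f)$ for all $f\colon V_\kappa\to V_\kappa$.
Then $V_{\kappa+1}\subset X$, and $\{j(f)(a)\mid f\colon V_\kappa\to V,\ a\in X\}$ is an elementary submodel of $N$ that is closed under $\kappa$-sequences and meets $D$ in $X$.
Collapsing it gives a closed $j_X\colon V\to N_X$ and an elementary $\pi_X\colon N_X\to N$ with $\pi_X\circ j_X=j$ and $\pi_X\uphar V_{\kappa+1}=\id$.
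We call $X$ \emph{small} if $|X|<|V_{\kappa+\omega}|$.
In that case $j_X\in D$.

For $a\in X$, we write $(X,a)$ for $(j_X,\pi_X^{-1}(a))$, and $(X,a)^\theta$ for the constant marked iteration of length $\theta$.
In particular, $(D,a)=(j,a)$.
For $0<\theta<\kappa$, define equivalence relations $\sim^\theta_m$ on $D$ by recursion on $m<\omega$:
\begin{itemize}
\item $a\sim^\theta_0b$ if $(D,a)^\theta\equiv(D,b)^\theta$, and
\item $a\sim^\theta_{m+1}b$ if $a\sim^\theta_mb$, for every $c\in D$ there is $d\in D$ with $\langle a,c\rangle\sim^\theta_m\langle b,d\rangle$, and the same holds with $a$ and $b$ exchanged.
\end{itemize}
Using characteristic functions as terms, we see that $a\sim_0^\theta b$ implies that $a$ and $b$ have the same measure.

\begin{dfn}
Let $0<\theta<\kappa$.
A hull $X$ is \emph{$\theta$-faithful} if
\begin{itemize}
\item[(F1)] $(X,a)^\theta\equiv(D,a)^\theta$ for all $a\in X$, and
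\item[(F2)] whenever $a,b,c\in X$ and $a\sim^\theta_{m+1}b$, there is $d\in X$ with $\langle a,c\rangle\sim^\theta_m\langle b,d\rangle$.
\end{itemize}
A hull $Y\subset X$ is \emph{$(\theta,m)$-full in $X$} if for all $b\in Y$ and $c\in X$, there is $d\in Y$ with $\langle b,c\rangle\sim^\theta_m\langle b,d\rangle$.
Finally, $\theta$ is \emph{good} if
\begin{itemize}
\item[(G1)] $(D,a)^\theta$ is transparent for all $a\in D$,
\item[(G2)] $(D,\emptyset)^\theta\equiv(\id,\emptyset)^\theta$, that is, the $\theta$-th iteration map by $j$ is correct, and
\item[(G3)] there is $c_\theta\colon D\to D$ such that every hull closed under $c_\theta$ is $\theta$-faithful.
\end{itemize}
\end{dfn}

For hulls, closure under at most $\kappa$ finitary functions on $D$ is equivalent to closure under one unary function.
Since (F2) can be secured by closing under countably many functions, only (F1) matters when we verify (G3).

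\begin{lem}\label{smallhull}
If $\theta$ is good, $m<\omega$ and $a\in D$, then $a$ belongs to a small hull that is closed under $c_\theta$ and $(\theta,m)$-full in $D$.
\end{lem}
\begin{proof}
Each $b\in D$ lies in a $\theta$-faithful hull $X$ of size $2^\kappa$.
The $\sim_0^\theta$-class of $b$ is determined by $(j_X,\pi_X^{-1}(b))$, which has hereditary size $2^\kappa$.
So $\sim^\theta_0$ has at most $|V_{\kappa+2}|$ classes.
By induction, $\sim^\theta_m$ has at most $\chi=|V_{\kappa+m+2}|$ classes.
For each class, choose a function sending $b$ to some $d$ with $\langle b,d\rangle$ in that class, if there is one.
As $\chi^\kappa=\chi$, some hull of size $\chi$ contains $a$ and is closed under these functions and $c_\theta$.
\end{proof}

The following lemma takes the place of Gitik's forcing.
Each step of its back-and-forth argument loses one degree of accuracy on every block.
Only finitely many blocks run out of accuracy at a time, and transparency lets us repair them.

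\begin{lem}\label{replace}
Let $\theta<\kappa$ and let $I_n=[\alpha_n,\beta_n)$, for $n<\ell\leq\omega$, be pairwise disjoint nonempty subintervals of $\theta$, of order types $\theta_n$.
Let $X$ and $X_n\subset X$ be hulls containing $a$.
Suppose that for each $n$,
\begin{enumerate}
\item either $\alpha_n=0$, or $\alpha_n$ is good and $X$ is $\alpha_n$-faithful,
\item $X$ and $X_n$ are $\theta_n$-faithful, and
\item $X_n$ is $(\theta_n,n)$-full in $X$.
\end{enumerate}
Then $(X,a)^\theta$ is $\equiv$-equivalent to the marked iteration that is $(X_n,a)$ on each $I_n$ and $(X,a)$ elsewhere.
\end{lem}
\begin{proof}
Call a pair $(p,q)$ of marked iterations of length $\theta$ \emph{matched} if
\begin{itemize}
\item outside $\bigcup_nI_n$, both have the same constant value $(X,c)$,
\item on each $I_n$, $p$ has a constant value $(X,a_n)$,
\item for finitely many $n$, which we call \emph{settled}, $q$ agrees with $p$ on $I_n$, and
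\item for the other $n$, $q$ has a constant value $(X_n,b_n)$ on $I_n$ with $a_n\sim^{\theta_n}_{m_n}b_n$, where $n\mapsto m_n$ is finite-to-one.
\end{itemize}
The pair in the lemma is matched.
We show by induction on $\gamma\in\{\alpha_n\mid n<\ell\}\cup\{\theta\}$ that $p\uphar\gamma\equiv q\uphar\gamma$ for all matched pairs.

\begin{claim}\label{settle}
Let $(p,q)$ be matched and let $q^*$ result from $q$ by copying $p$ on $I_n$.
Then $q^*\uphar\gamma\equiv q\uphar\gamma$.
\end{claim}
\begin{proof}
We may assume that $I_n\subset\gamma$ and that $n$ is not settled.
The seeds of $p\uphar\alpha_n$ can be combined into a single element of $X$, so $p\uphar\alpha_n$ is transparent by (1).
By the induction hypothesis at $\alpha_n<\gamma$, so is $q\uphar\alpha_n$.
By (2),
\[
(X_n,b_n)^{\theta_n}\equiv(D,b_n)^{\theta_n}\equiv(D,a_n)^{\theta_n}\equiv(X,a_n)^{\theta_n}.
\]
So $q^*\uphar\beta_n\equiv q\uphar\beta_n$, and Lemma \ref{transparent}(1) finishes the proof.
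\end{proof}

Let $R$ consist of the maps $t[p\uphar\gamma]\mapsto t[q\uphar\gamma]$, where $(p,q)$ is matched and $t$ ranges over a countable set of terms.
These maps are well-defined and order preserving, since corresponding seeds have the same measure.
Let $h\in R$ come from $(p,q)$.
Settle the finitely many $n$ with $m_n=0$ by copying $p$ on $I_n$.
By Claim \ref{settle}, the new pair gives a map $h^*\approx h$.
In view of Lemma \ref{backforth}, it suffices to extend $h^*$ within $R$ so that its domain, or its range, contains a given countable set $y$ of ordinals.

For the domain, find $c'\in X$ such that all elements of $y$ are values of terms in $(X,c')^\gamma$.
Pair every seed of $p$ with $c'$, and do the same in $q$ outside the unsettled blocks.
For unsettled $n$, (F2) gives $d\in X$ with $\langle a_n,c'\rangle\sim^{\theta_n}_{m_n-1}\langle b_n,d\rangle$.
Then (3) gives $d_n\in X_n$ with $\langle b_n,d\rangle\sim^{\theta_n}_n\langle b_n,d_n\rangle$.
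Replace $b_n$ by $\langle b_n,d_n\rangle$.
The resulting pair is matched, with $\min(m_n-1,n)$ in place of $m_n$.

For the range, find $d_n\in X_n$ for unsettled $n$, and $c'\in X$ for the remaining indices, such that all elements of $y$ are values of terms on the $q$-side with these seeds.
By (F2), there are $c'_n\in X$ with $\langle a_n,c'_n\rangle\sim^{\theta_n}_{m_n-1}\langle b_n,d_n\rangle$.
Pairing the old seeds with the new ones again gives a matched pair.
\end{proof}

\begin{lem}\label{good}
Every $\theta<\kappa$ that is a successor or has uncountable cofinality is good.
\end{lem}
\begin{proof}
We argue by induction on $\theta$.
For $\theta=1$, use Lemma \ref{transparent}(2) and the correctness of $j$ and of each $\pi_X$.
If $\theta=\eta+1$ and $\eta$ is good, then (G1)--(G3) pass from $\eta$ and $1$ to $\theta$ by Lemma \ref{transparent}.
For example, if $X$ is $\eta$-faithful, then
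\[
(X,a)^\eta\cat(X,a)\equiv(D,a)^\eta\cat(X,a)\equiv(D,a)^\eta\cat(D,a).
\]
Two cases remain.

\smallskip
\emph{Case 1: $\cf\theta>\omega$.}
Let $X$ be a hull closed under $c_\xi$ for all successors $\xi<\theta$; this includes $X=D$.
Let $\xi<\xi'<\theta$ be successors, and let $\vec t$ be a sequence of terms supported in $\xi$.
By (G1) for $\xi$ and (G2) for the order type of $[\xi,\xi')$, we have $\vec t\,[(D,a)^\xi]\simeq\vec t\,[(D,a)^{\xi'}]$.
By faithfulness, the same holds with $X$ in place of $D$ for $a\in X$.
This says that the map $i_{\xi\xi'}$ of the iteration by $j_X$ is correct.
By Corollary \ref{dirlim}, so is $i_{\xi\theta}$.

Any $\omega$-sequence $\vec t$ of terms for length $\theta$ is supported in some successor $\xi<\theta$.
Hence
\[
\vec t\,[(X,a)^\theta]\simeq\vec t\,[(X,a)^\xi]\simeq\vec t\,[(D,a)^\xi]\simeq\vec t\,[(D,a)^\theta].
\]
This gives (G3), and reduces (G2) to (G2) for $\xi$.
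By Lemma \ref{basic}(2), it also shows that for any countably many terms, the initial segment $(D,a)^\theta$ of $(D,a)^\theta\cat q$ can be shortened to some $(D,a)^\xi$ without changing the $\simeq$-class of the values.
Here $\xi$ depends only on the supports, so (G1) follows from (G1) for $\xi$.

\smallskip
\emph{Case 2: $\theta=\eta+1$ and $\cf\eta=\omega$.}
Choose $0=\alpha_0<\alpha_1<\cdots$ cofinal in $\eta$ such that each $\alpha_{n+1}$ is a successor.
The order type $\theta_n$ of $I_n=[\alpha_n,\alpha_{n+1})$ is a successor below $\eta$.
So all $\theta_n$ and $\alpha_{n+1}$ are good.
For each $a\in D$, use Lemma \ref{smallhull} to choose small hulls $Y_n(a)\ni a$ that are closed under $c_{\theta_n}$ and $(\theta_n,n)$-full in $D$.
Let $r(a)$ be the marked iteration of length $\eta$ that is $(Y_n(a),a)$ on $I_n$.
Then $r(a)\in D$.\footnote{The sizes of the $Y_n(a)$ may be cofinal in $|V_{\kappa+\omega}|$. This is why we need $V_{\kappa+\omega+1}\subset N$.}
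By Lemmas \ref{replace} and \ref{transparent}(1),
\begin{equation}\label{reduce}
(D,a)^\theta\equiv r(a)\cat(D,a).
\end{equation}
So (G1) follows from Lemma \ref{transparent}(3).
By Claim \ref{fixed}, the embedding of $r(\emptyset)\cat(D,\emptyset)$ agrees with $j$ on the ordinals, which gives (G2).

For (G3), choose functions $w_n$ such that, for $b\in Y_n(a)$ and $c\in D$,
\[
w_n(a,b,c)\in Y_n(a)\quad\text{and}\quad\langle b,c\rangle\sim^{\theta_n}_n\langle b,w_n(a,b,c)\rangle.
\]
Let $X$ be a hull closed under $a\mapsto r(a)$, under all $w_n$, $c_{\theta_n}$ and $c_{\alpha_{n+1}}$, and under the partial functions $(a,b)\mapsto\pi_{Y_n(a)}(b)$ and $(a,b)\mapsto\pi_{Y_n(a)}^{-1}(b)$ on $D$.
Fix $a\in X$ and put $X_n=X\cap Y_n(a)$.
Then $X_n$ is a $\theta_n$-faithful hull that is $(\theta_n,n)$-full in $X$.
By Lemma \ref{replace}, $(X,a)^\eta\equiv\bar r$, where $\bar r$ is $(X_n,a)$ on $I_n$.

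We check that $\bar r=\pi_X^{-1}(r(a))$.
Let $k=j_{Y_n(a)}$, which belongs to $X$.
Then $\pi_X^{-1}(k)$ sends $A\subset V_\kappa$ to the pointwise image of $k(A)\cap X$ under $\pi_X^{-1}$.
By the closure of $X$, $\pi_{Y_n(a)}$ restricts to an isomorphism
\[
\bigl(k(V_\kappa)\cap X,\in,k(A)\cap X\bigr)_{A\subset V_\kappa}\cong\bigl(X_n,\in,j(A)\cap X_n\bigr)_{A\subset V_\kappa}.
\]
Taking transitive collapses, we get $\pi_X^{-1}(k)=j_{X_n}$ and $\pi_X^{-1}(\pi_{Y_n(a)}^{-1}(a))=\pi_{X_n}^{-1}(a)$, as required.

The value of a term $f(\vec x,y)$ in $\bar r\cat(X,a)$ is $(\vec x\mapsto j_X(f)(\vec x,\pi_X^{-1}(a)))[\bar r]$.
By Lemma \ref{basic}(3), this can be computed in $N_X$, and $\pi_X$ sends it to the value of $f$ in $r(a)\cat(D,a)$.
Since $\pi_X$ is correct, \eqref{reduce} yields
\[
(X,a)^\theta\equiv\bar r\cat(X,a)\equiv r(a)\cat(D,a)\equiv(D,a)^\theta.\qedhere
\]
\end{proof}

From here on, $M_\theta$ denotes the $\theta$-th iterate by $j$.
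Any order preserving map $\theta\to\theta'$ induces an elementary embedding $M_\theta\to M_{\theta'}$ by moving the supports in \eqref{value}.

\begin{lem}\label{shift}
Let $\zeta,\zeta'$ be countable successor ordinals.
Let $\sigma\colon\zeta+1\to\zeta'+1$ be strictly increasing and continuous, with $\sigma(0)=0$ and $\sigma(\zeta)=\zeta'$, and suppose that $\sigma$ sends successors to successors.
Define $\hat\sigma\colon\omega_1\zeta\to\omega_1\zeta'$ by $\hat\sigma(\omega_1\nu+\xi)=\omega_1\sigma(\nu)+\xi$ for $\xi<\omega_1$.
Then the embedding $M_{\omega_1\zeta}\to M_{\omega_1\zeta'}$ induced by $\hat\sigma$ is correct.
\end{lem}
\begin{proof}
Write a given $\omega$-sequence of ordinals as $\vec t\,[(D,a)^{\omega_1\zeta}]$.
Its image is $(\hat\sigma\vec t\,)[(D,a)^{\omega_1\zeta'}]$.
Choose a countable successor $\xi_0$ such that all supports in $\vec t$ are contained in $\bigcup_{\nu<\zeta}[\omega_1\nu,\omega_1\nu+\xi_0)$.
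Let $\nu_n$, for $n<\ell\leq\omega$, list the $\nu<\zeta$ with $\sigma(\nu+1)>\sigma(\nu)+1$.
Write $\sigma(\nu_n+1)=\nu_n^*+1$ and put
\[
\alpha_n=\omega_1\sigma(\nu_n)+\xi_0,\qquad\beta_n=\omega_1\nu_n^*+\xi_0.
\]
The intervals $[\alpha_n,\beta_n]$ are pairwise disjoint and avoid the supports in $\hat\sigma\vec t$.
The complement of $\bigcup_n[\alpha_n,\beta_n)$ in $\omega_1\zeta'$ has order type $\omega_1\zeta$, and its increasing enumeration agrees with $\hat\sigma$ on the supports in $\vec t$.

Both $\alpha_n$ and the order type of $[\alpha_n,\beta_n)$ are successors, so they are good by Lemma \ref{good}.
By Lemmas \ref{smallhull} and \ref{replace}, there are small hulls $X_n$ such that $(D,a)^{\omega_1\zeta'}\equiv q$, where $q$ is $(X_n,a)$ on $[\alpha_n,\beta_n)$ and $(D,a)$ elsewhere.
By Lemma \ref{absorb}, $(\hat\sigma\vec t\,)[q]=\vec t\,[(D,a)^{\omega_1\zeta}]$.
\end{proof}

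\begin{proof}[Proof of Theorem \ref{reflection}]
We apply the preceding lemmas inside $M$.
As $M$ is countably closed, the maps that are correct in $M$ are correct in $V$.
Continue the iteration of $M$ by $j$ through all ordinals of $V$, and put $\kappa_\theta=i_{0\theta}(\kappa)$.
The representation \eqref{value} remains valid, since its proof did not use a bound on the length.

Let $\Omega$ be an ordinal of uncountable cofinality.
Call $B\subset\Omega$ \emph{suitable} if $B$ is countable and closed, $0\in B$, and every element of $B$ of cofinality $\omega$ is a limit point of $B$.
Every countable subset of $\Omega$ is contained in a suitable set, and the order type $\zeta_B$ of a suitable set is a successor.
If $B\subset B'$ are suitable, then no isolated point of $B$ is a limit point of $B'$.
So the inclusion induces a map $\zeta_B+1\to\zeta_{B'}+1$ as in Lemma \ref{shift}, and hence a correct embedding $M_{\omega_1\zeta_B}\to M_{\omega_1\zeta_{B'}}$.

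These embeddings form a countably directed system with direct limit $M_{\omega_1\Omega}$.
Thus $M_{\omega_1\Omega}$ is well-founded, and the maps into it are correct by Corollary \ref{dirlim}.
Compose the map for $B=\{0\}$ with $i_{0\omega_1}$, which is correct by (G2).
We find that $i_{0,\omega_1\Omega}$ is correct.
It fixes all ordinals below $\kappa$, so
\[
\Ch_\kappa\prec\Ch_{\kappa_{\omega_1\Omega}}.
\]
The function $\Omega\mapsto\kappa_{\omega_1\Omega}$ is increasing and continuous.
Hence for each $n$ there is $\Omega$ of cofinality $\omega_1$ with $\Ch_{\kappa_{\omega_1\Omega}}\prec_{\Sigma_n}\CM$.
Therefore $\Ch_\kappa\prec\CM$.
\end{proof}

Let $\mathsf{ZFC}^{**}$ be a finite fragment of $\mathsf{ZFC}$ that suffices for the choices made inside $W$ in the next proof.

\begin{cor}\label{samereals}
Let $W$ be a transitive model of $\mathsf{ZFC}^{**}$ containing all reals, in which $\kappa$ is $(\kappa+\omega+1)$-strong.
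Then every set of reals in $\CM$ belongs to $W$, and $\CM$ and $\Ch_\kappa^W$ have the same theory with real parameters.
\end{cor}
\begin{proof}
In $W$, choose $\gamma$ of uncountable cofinality such that $V_\gamma$ satisfies $\mathsf{ZFC}^*$ and sees the strength of $\kappa$.
Still in $W$, take a countably closed elementary submodel of $V_\gamma$ of size continuum containing $\kappa$.
Let $M$ be its transitive collapse and $\bar\kappa$ the image of $\kappa$.
Since $W$ contains a surjection from $\R$ onto $M$ and all $\omega$-sequences of reals, $M$ is countably closed in $V$.
By Theorem \ref{reflection}, $\Ch^M_{\bar\kappa}=\Ch_{\bar\kappa}\prec\CM$.
This gives the second assertion.
It also gives the first, because $\power(\R)^{\CM}$ is definable in $\CM$ and so belongs to $\Ch_{\bar\kappa}\subset W$.
\end{proof}

\section{Determinacy and generic invariance}

We begin with the results of Martin, Steel and Woodin that we need.
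For $g\subset\Col(\omega,{<}\lambda)$ generic, let $\R^*_g=\bigcup_{\xi<\lambda}\R^{V[g\uphar\xi]}$.
For a ${<}\lambda$-universally Baire set $A$, let $A^*_g\subset\R^*_g$ be its canonical extension.

\begin{thm}[see \cite{Tower, DMT}]\label{known}
Let $\lambda$ be a limit of Woodin cardinals.
\begin{enumerate}
\item Every ${<}\lambda$-universally Baire set is determined.
\item The derived model $\mathsf{DM}$ at $\lambda$, whose reals are $\R^*_g$, satisfies $\mathsf{AD}^+$.
If $A$ is ${<}\lambda$-universally Baire, then $A^*_g\in\mathsf{DM}$ and $(\mathsf{HC},\in,A)\prec(\mathsf{HC}^{\mathsf{DM}},\in,A^*_g)$.
\item (Tree production.) Let $\phi(v)$ be a formula about reals.
Suppose that $\phi$ is absolute between $V[g]$ and $V[g][h]$ for successive generic extensions by posets of size ${<}\lambda$.
Suppose also that $\phi$ is absolute between $V[G]$ and the generic ultrapower whenever $\delta<\lambda$ is Woodin and $G$ is generic for the countable stationary tower $\mathbb{Q}_{<\delta}$.
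Then $\{x\in\R\mid\phi(x)\}$ is ${<}\lambda$-universally Baire.
\end{enumerate}
\end{thm}

We also need a canonical model to which Corollary \ref{samereals} applies.
For this we use the theory of mice and of the core model below $0^{\P}$, the sharp for one strong cardinal, with the indexing of \cite{Zeman, Schindler}.
As in \cite{Mitchell}, we relativize it to a set of reals $S$.\footnote{See \cite{KR} for premice over a set of reals. After $S$ is collapsed to be countable they become premice over a real, and the $P$-construction of \cite{SILE} reverses this translation.}

For $\beta\in\{\omega,\omega+1\}$, let $\psi_\beta$ be the following sentence about a premouse: there is an extender, with critical point $\mu$, whose ultrapower map is elementary and fixes $V_\mu$ pointwise, and whose ultrapower is well-founded and agrees with the premouse below $\mu^{+\beta}$.
Fix a finite fragment $\mathsf{ZF}^*$ of $\mathsf{ZF}$ such that whenever an $\R$-premouse $\mathcal{Q}$ satisfies $\mathsf{ZF}^*+\psi_{\omega+1}$ as witnessed by $\mu$, and $g\subset\Col(\omega_1,\R)$ is generic over it,
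\[
\mathcal{Q}[g]\models\mathsf{ZFC}^{**}+\text{``$\mu$ is $(\mu+\omega+1)$-strong.''}
\]
This is possible because the extender lifts to $\mathcal{Q}[g]$, where $\mathsf{GCH}$ holds above $\mu$ and every subset of $\mu^{+\omega}$ has a name in $\mathcal{Q}\vert\mu^{+\omega+1}$.

\begin{dfn}
An $S$-premouse is \emph{adequate} if it satisfies $\mathsf{ZF}-\mathsf{Power}$ and has a proper initial segment satisfying $\mathsf{ZF}^*+\psi_{\omega+1}$.
It is \emph{minimal} if it is adequate and none of its proper initial segments is.
\end{dfn}

\begin{lem}\label{mice}
\leavevmode
\begin{enumerate}
\item Iterability of countable minimal premice is $\Pi^1_2$.
A minimal premouse is iterable if and only if the collapses of its countable elementary submodels are.
\item All iterable minimal $S$-premice have the same theory $T(S)$ with parameters from $S$.
If there is such a premouse, then there is one in which every element is definable from parameters in $S$.
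\item If some $\kappa$ is $(\kappa+\omega+1)$-strong, then $T(S)$ exists for every set of reals $S$.
\end{enumerate}
\end{lem}
\begin{proof}
Cutting $S^{\P}$ at the critical point of its last extender gives an adequate premouse.
So minimal premice are below $S^{\P}$, and their normal iterations are linear.
A failure of iterability therefore reflects to a countable iteration of a countable elementary submodel, and (1) follows.

In the comparison of two iterable minimal $S$-premice, minimality prevents either last model from being a proper initial segment of the other.
Neither side drops, because models of $\mathsf{ZF}-\mathsf{Power}$ are sound.
So the two have a common iterate by elementary maps fixing $S$ pointwise.
Every element of an $S$-premouse is uniformly definable from an ordinal and finitely many elements of $S$.
Hence the elements definable from parameters in $S$ form an elementary submodel.
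This proves (2).

For (3), we may assume that $S^{\P}$ does not exist, so that the core model $K=K(S)$ exists.
We use two of its standard properties (see \cite[Chapter 8]{Zeman} and \cite[Section 8]{Schindler}).
First, an elementary embedding of $K$ into a transitive class is the map of a normal iteration of $K$ without drops.
Second, by the inductive definition of $K$, $K\vert\rho$ depends only on $H_\rho$ for cardinals $\rho>|S|^{++}$.

Let $j\colon V\to N$ witness the strength of $\kappa$ and let $\rho=|V_{\kappa+\omega}|^+$.
Then $H_\rho\subset N$, so $K$ and $j(K)$ agree below $\rho$.
The first extender of the iteration giving $j\uphar K$ is therefore total on $K$, with critical point $\kappa$ and index at least $\rho\geq(\kappa^{+\omega+1})^K$.
Thus $K\models\psi_{\omega+1}$, and $K$ has an adequate initial segment.
\end{proof}

\begin{lem}\label{translate}
There is a recursive map $\phi\mapsto\phi^*$ such that for every adequate $\R$-premouse $\mathcal{N}$ and every real $x$,
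\[
\CM\models\phi(x)\iff\mathcal{N}\models\phi^*(x).
\]
Moreover, every set of reals in $\CM$ belongs to $\mathcal{N}$.
\end{lem}
\begin{proof}
Let $\mathcal{Q}$ be the least initial segment of $\mathcal{N}$ satisfying $\mathsf{ZF}^*+\psi_{\omega+1}$, with least witness $\mu$.
Let $\phi^*(x)$ say that $\Col(\omega_1,\R)$ forces over $\mathcal{Q}$ that $\Ch_\mu\models\phi(x)$.
If $g\subset\Col(\omega_1,\R)$ is $V$-generic, then $\CM^{V[g]}=\CM$, and Corollary \ref{samereals} applies in $V[g]$ to $\mathcal{Q}[g]$.
This gives the equivalence.
It also shows that any $A\in\power(\R)\cap\CM$ is $\tau^g$ for some $\tau\in\mathcal{Q}$.
If $p$ forces $\tau=\check A$ over $V$, then $A=\{x\mid p\Vdash\check x\in\tau\}\in\mathcal{Q}$.
\end{proof}

The next lemma is Woodin's argument for $\R^{\#}$, applied to $T(\R)$.

\begin{lem}\label{symmetric}
Let $\lambda$ be the supremum of Woodin cardinals $\delta_0<\delta_1<\cdots$, and let $\kappa>\lambda$ be $(\kappa+\omega+1)$-strong.
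If $g\subset\Col(\omega,{<}\lambda)$ is $V$-generic, then $T(\R^V)\subset T(\R^*_g)^{V[g]}$.
\end{lem}
\begin{proof}
Suppose that $\phi(x)\in T(\R)$ is a counterexample.
By homogeneity, the empty condition forces $\neg\phi(x)\in T(\R^*_{\dot g})$.
Let $\mathcal{N}$ be an iterable minimal $\R$-premouse, and let $V_\Theta$ be a sufficiently elementary initial segment of $V$ with $\cf\Theta>\kappa$.

We use the following fact from \cite[Section 2.7]{Tower}.
Suppose that $Z\prec V_\Theta$ is countable, $\xi<\delta<\kappa$ belong to $Z$, and $\delta$ is Woodin.
Then there is a countable $Z'\prec V_\Theta$ such that $Z\subset Z'$, $Z'\cap V_\xi=Z\cap V_\xi$, and every predense subset of $\mathbb{Q}_{<\delta}$ in $Z'$ has an element $a\in Z'$ with $Z'\cap\bigcup a\in a$.
Apply this to $\delta_0,\delta_1,\dots$ in turn, taking $\xi=\delta_n+2$ for $\delta_{n+1}$.
In the union we obtain a countable $Z\prec V_\Theta$ that contains $x,\mathcal{N},\kappa,\langle\delta_n\mid n<\omega\rangle$ and has the last property for every $\delta_n$.

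Let $\pi\colon P\to V_\Theta$ invert the collapse of $Z$, and use bars for preimages.
Then
\[
G_n=\bigl\{a\in\mathbb{Q}^P_{<\bar\delta_n}\bigm| Z\cap\textstyle\bigcup\pi(a)\in\pi(a)\bigr\}
\]
is $P$-generic for each $n$.
Let $P^*$ be the direct limit of the ultrapowers of $P$ by the $G_n$.
For $f\in P$ with domain $a\in G_n$, send $[f]$ to $\pi(f)(Z\cap\bigcup\pi(a))$.
This is an elementary embedding of $P^*$ into $V_\Theta$ through which $\pi$ factors.
The reals of $P^*$ are $S=\bigcup_n\R^{P[G_n]}$, and $\omega_1^{P[G_n]}=\bar\delta_n$.
By the characterization of the reals of a symmetric collapse \cite[Lemma 3.1.5]{Tower}, $S=\R^*_h$ for some $P$-generic $h\subset\Col(\omega,{<}\bar\lambda)$.

The image of $\bar{\mathcal{N}}$ in $P^*$ is a minimal $S$-premouse that embeds into $\mathcal{N}$.
So it is iterable, and $\phi(x)\in T(S)$.
On the other hand, $P[h]$ satisfies that some countable iterable minimal $S$-premouse satisfies $\neg\phi(x)$.
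Since $P$ embeds into $V_\Theta$, it is iterable by a normal measure on $\bar\kappa$.
The iterations lift to $P[h]$ without changing its reals, so $P[h]$ is $\Sigma^1_2$-correct.
By Lemma \ref{mice}(1), $\neg\phi(x)\in T(S)$, a contradiction.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{main}
Suppose that $\lambda$ is a limit of Woodin cardinals and that $\kappa>\lambda$ is $(\kappa+\omega+1)$-strong.
Then
\begin{enumerate}
\item no forcing in $V_\lambda$ changes the theory of $\CM$ with real parameters,
\item every set of reals in $\CM$ is ${<}\lambda$-universally Baire, and
\item $\CM\models\mathsf{AD}^+$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $g$ be generic for a poset in $V_\lambda$, and let $\lambda'\leq\lambda$ be the supremum of the first $\omega$ Woodin cardinals above its rank.
A $\Col(\omega,{<}\lambda')$-extension of $V[g]$ is also a $\Col(\omega,{<}\lambda')$-extension of $V$, with the same symmetric reals.
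Applying Lemma \ref{symmetric} in $V$ and in $V[g]$, we get $T(\R)^V\subset T(\R)^{V[g]}$.
So (1) follows from Lemma \ref{translate}.

For (2), regard $T(\R)$ as a set of reals and apply Theorem \ref{known}(3) to the formula $v\in T(\R)$.
The first absoluteness requirement holds by the previous paragraph, applied in small generic extensions.
For the second, the generic ultrapower by $G\subset\mathbb{Q}_{<\delta}$ is countably closed in $V[G]$.
By Lemma \ref{mice}(1), its iterable minimal $\R^{V[G]}$-premouse is iterable in $V[G]$.
Thus $T(\R)$ is ${<}\lambda$-universally Baire.
By Lemmas \ref{translate} and \ref{mice}(2), every set of reals in $\CM$ is a continuous preimage of $T(\R)$.

By (2) and Theorem \ref{known}(1), $\CM\models\mathsf{AD}$.
Also $\CM\models\mathsf{DC}$ by countable closure.
As in \cite{GS}, we use that over $\mathsf{ZF}+\mathsf{AD}+\mathsf{DC}_{\R}$, the failure of $\mathsf{AD}^+$ is equivalent to a sentence of the form $\exists A\subset\R\ (\mathsf{HC},\in,A)\models\chi$.\footnote{This follows from the Coding Lemma and Woodin's theorem on the locality of $\infty$-Borel codes; see \cite{ADplus}.}
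A witness $A\in\CM$ would be ${<}\lambda$-universally Baire.
Then $A^*_g$ would be a witness in the derived model, contrary to Theorem \ref{known}(2).
\end{proof}

Below a Woodin cardinal there are unboundedly many $\kappa$ that are $(\kappa+\omega+1)$-strong.
So Theorem \ref{main} has the following consequence.

\begin{cor}
If there are $\omega+1$ Woodin cardinals, then $\CM\models\mathsf{AD}^+$.
If there is a proper class of Woodin cardinals, then in every set generic extension, $\CM\models\mathsf{AD}^+$ and all sets of reals in $\CM$ are universally Baire.
\end{cor}

The large cardinals need only exist in an iterable model.

\begin{thm}\label{iterable}
Let $M$ be a countable transitive model of $\mathsf{ZFC}$ and let $\vec E\in M$ be a sequence of extenders such that
\begin{itemize}
\item in $M$, $\vec E$ witnesses that $\lambda$ is a limit of Woodin cardinals and that $\kappa>\lambda$ is $(\kappa+\omega+1)$-strong, and
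\item $(M,\vec E)$ has a universally Baire $\omega_1$-iteration strategy $\Sigma$ for normal trees.\footnote{As in \cite{GS}, it is understood that the canonical extensions of $\Sigma$ to set generic extensions are iteration strategies there. By the homogeneity of the collapse, they also apply to trees of length $\omega_1$.}
\end{itemize}
Then $\CM\models\mathsf{AD}^+$ in every set generic extension, and no set forcing changes the theory of $\CM$ with real parameters.
\end{thm}
\begin{proof}
We may assume that $\lambda$ is the supremum of the first $\omega$ cardinals that are Woodin as witnessed by $\vec E$.
Fix a real $x$.
A genericity iteration at the first of them gives a countable $\Sigma$-iterate $M'$ and a generic $g'\in V$ for the collapse of its image such that $x\in M'[g']$.
By Theorem \ref{main}, $\CM^{M'[g']}\models\mathsf{AD}^+$.
So it suffices to show that for every set generic extension $V'$ of $V$ and every formula $\phi$,
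\[
\CM^{V'}\models\phi(x)\iff\CM^{M'[g']}\models\phi(x).
\]

Let $S=\R^{V'}$ and let $H\subset\Col(\omega,S)$ be $V'$-generic.
In $V'[H]$, continue the iteration by an $\R$-genericity iteration at the remaining Woodin cardinals (see \cite[Section 7]{Outline}).
We get an elementary $i\colon M'[g']\to M''[g']$ and an $M''[g']$-generic $h$ for the Levy collapse up to the image of $\lambda$ such that $\R^*_h=S$.
The tree can be continued by iterating an extender on the image of $\kappa$ any countable number of times.
Hence $M''[g'][h]$ is $\Sigma^1_2$-correct in $V'[H]$.
By Lemma \ref{mice}, $T(S)$ exists in $V'[H]$ and is computed correctly in $M''[g'][h]$.

By homogeneity, $T(S)\in V'$.
So $V'$ contains the pointwise definable minimal $S$-premouse with this theory.
By Lemma \ref{translate} in $V'$, $\CM^{V'}\models\phi(x)$ if and only if $\phi^*(x)\in T(S)$.
By Lemmas \ref{symmetric} and \ref{translate} in $M''[g']$, this holds if and only if $\CM^{M''[g']}\models\phi(x)$.
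The elementarity of $i$ completes the proof.
\end{proof}

The proof applies equally to a fine structural mouse iterated by its total extenders.
In particular it applies to the hod pair of \cite{GS}, with $\lambda$ the supremum of the first $\omega$ Woodin cardinals and $\kappa$ below the next one.

It remains to show that the degree of strength in Theorem \ref{main} is optimal.
We combine Mitchell's lower bound with Woodin's construction of Woodin cardinals from determinacy.

\begin{thm}[{Mitchell, \cite[Theorem 1.5(1)]{Mitchell}}]\label{lower}
Suppose that no $\R$-mouse has a last extender of length $\mu^{+\omega+1}$, where $\mu$ is its critical point.
Then $K(\R)^{\CM}$ is an iterate of $K(\R)$ without drops.
\end{thm}

\begin{thm}[{Woodin, \cite[Section 6.2]{KW}}]\label{prikry}
Assume $\mathsf{ZF}+\mathsf{AD}$ and let $Y$ be a set.
There is a Prikry forcing $\mathbb{P}_Y$ through the $Y$-degrees such that if $G\subset\mathbb{P}_Y$ is generic with Prikry sequence $s$, then $\mathrm{HOD}^{V[G]}_{Y,s,V}$ satisfies $\mathsf{ZFC}$ and has infinitely many Woodin cardinals below $\omega_1^V$.
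\end{thm}

\begin{thm}\label{optimal}
Let $\mathsf{T}$ be the theory $\mathsf{ZFC}$ $+$ ``there is a $(\kappa+\omega)$-strong cardinal $\kappa$ above a limit of Woodin cardinals.''
If $\mathsf{T}$ is consistent, then it does not prove $\CM\models\mathsf{AD}$.
\end{thm}
\begin{proof}
By the second incompleteness theorem, it suffices to assume $\mathsf{T}$ and $\CM\models\mathsf{AD}$ and to produce a set model of $\mathsf{T}$.

Since there is a Woodin cardinal, Lemma \ref{mice}(3) gives an $\R$-mouse $\mathcal{Q}\models\mathsf{ZF}^*+\psi_{\omega+1}$.
Let $\mu$ be the critical point of a witnessing extender.
The restriction of this extender to $\mu^{+\omega}$ belongs to its ultrapower, so $\mathcal{Q}\vert\mu\models\mathsf{ZF}+\psi_\omega$ by reflection.
Let $\mathcal{P}$ be the least initial segment of $\mathcal{Q}$ satisfying $\mathsf{ZF}+\psi_\omega$.
By condensation, $\mathcal{P}$ is pointwise definable from reals.
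By comparison, it is an initial segment of every $\R$-mouse that has a proper initial segment satisfying $\mathsf{ZF}+\psi_\omega$.

\begin{claim}
$\mathcal{P}\models\mathsf{AD}$.
\end{claim}
\begin{proof}
Let $g\subset\Col(\omega_1,\R)$ be $V$-generic and let $W=L(\mathcal{P})[g]$.
By the reflection argument just given, a mouse of the kind excluded in Theorem \ref{lower} has $\mathcal{P}$ below the critical point of its last extender, and so yields $\mathcal{P}^{\#}$.
Hence $W$ has no such mouse.
As $\mathcal{P}$ is an initial segment of $K(\R)^W$, Theorem \ref{lower} shows that every set of reals $A\in\mathcal{P}$ lies in some $\Ch_\alpha^W$.

In $W$, collapse a countably closed elementary submodel of a large rank initial segment that has size continuum and contains $A$ and $\alpha$.
As in Corollary \ref{samereals}, the collapse is countably closed in $V[g]$.
So $A\in\CM^{V[g]}=\CM$, and $A$ is determined.
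\end{proof}

Replace $\mathcal{P}$ by the collapse of a countable elementary submodel.
Let $E\in\mathcal{P}$ witness $\psi_\omega$, with critical point $\kappa$ and ultrapower map $j\colon\mathcal{P}\to\mathcal{P}'$.
Put $\rho=(\kappa^{+\omega})^{\mathcal{P}}$ and $Y=(\mathcal{P}\vert\rho,E)$.
Apply Theorem \ref{prikry} in $\mathcal{P}$ to get $G$, $s$ and $\mathcal{H}=\mathrm{HOD}^{\mathcal{P}[G]}_{Y,s,\mathcal{P}}$.
Since $\mathbb{P}_Y$ has rank below $\omega+\omega$, $j$ lifts to $j\colon\mathcal{P}[G]\to\mathcal{P}'[G]$.
Both $G$ and the lifted map are definable from $Y$, $s$ and $\mathcal{P}$.
So $j(\mathcal{H})\subset\mathcal{H}$, and the extender $F$ of length $\rho$ derived from $j\uphar\mathcal{H}$ belongs to $\mathcal{H}$.

Fix a surjection $u\colon\rho\times\R^{\mathcal{P}}\to\mathcal{P}\vert\rho$, definable over $\mathcal{P}\vert\rho=\mathcal{P}'\vert\rho$, that maps $\kappa^{+n}\times\R^{\mathcal{P}}$ onto $\mathcal{P}\vert\kappa^{+n}$ for each $n$.
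Here the successors are computed in $\mathcal{P}$.
Let $A\in\mathcal{H}$ be a subset of $\kappa^{+n}$.
By acceptability, $A$ has a name in $\mathcal{P}\vert\kappa^{+n+1}$.
So for some least $\xi<\kappa^{+n+1}$, the set
\[
B=\{x\in\R^{\mathcal{P}}\mid u(\xi,x)^G=A\}
\]
is nonempty.
Now $B$ is ordinal definable in $\mathcal{P}[G]$ from $Y,s,\mathcal{P}$, and $j(B)=B$.
Hence $B$ is ordinal definable in $\mathcal{P}'[G]$ from $j(Y),s,\mathcal{P}'$.
So are $u$ and $G$, and therefore $A\in j(\mathcal{H})$.

The pair $(\xi,B)$ determines $A$, and there are fewer than $\kappa$ possibilities for $B$.
Thus $\rho$ is a strong limit cardinal of $\mathcal{H}$, and $\mathcal{H}$ and $j(\mathcal{H})$ have the same bounded subsets of $\rho$.
It follows that $F$ witnesses in $\mathcal{H}$ that $\kappa$ is $(\kappa+\omega)$-strong.
Since $\kappa>\omega_1^{\mathcal{P}}$, we conclude that $\mathcal{H}\models\mathsf{T}$.
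\end{proof}

We close with three questions.
Theorem \ref{lower} and Lemma \ref{translate} agree on the length of the relevant extender, but they do not identify the least $\R$-mouse missing from $\CM$; which mouse is it?
Does $\CM\models\mathsf{AD}$ in all set generic extensions imply that the theory of $\CM$ is generically invariant?
Finally, our argument does not treat the club filters that Woodin adds to $\CM$ in \cite{DetGen}.
What is the optimal hypothesis for determinacy in that larger model?

\begin{thebibliography}{99}

\bibitem{Chang}
C.~C. Chang, \emph{Sets constructible using $L_{\kappa\kappa}$}, Axiomatic Set Theory, Proc. Sympos. Pure Math. 13, Part I, Amer. Math. Soc., 1971, 1--8.

\bibitem{GMS}
T.~Gappo, S.~M\"uller and G.~Sargsyan, \emph{Chang models over derived models with supercompact measures}, arXiv:2307.08607.

\bibitem{GS}
T.~Gappo and G.~Sargsyan, \emph{Determinacy in the Chang model}, arXiv:2302.06487.

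\bibitem{Gitik}
M.~Gitik, \emph{Blowing up power of a singular cardinal---wider gaps}, Ann. Pure Appl. Logic \textbf{116} (2002), 1--38.

\bibitem{KW}
P.~Koellner and W.~H. Woodin, \emph{Large cardinals from determinacy}, Handbook of Set Theory, Springer, 2010, 1951--2119.

\bibitem{Kunen}
K.~Kunen, \emph{A model for the negation of the axiom of choice}, Cambridge Summer School in Mathematical Logic, Lecture Notes in Math. 337, Springer, 1973, 489--494.

\bibitem{Tower}
P.~B. Larson, \emph{The stationary tower}, University Lecture Series 32, Amer. Math. Soc., 2004.

\bibitem{ADplus}
P.~B. Larson, \emph{Extensions of the axiom of determinacy}, University Lecture Series 78, Amer. Math. Soc., 2023.

\bibitem{Mitchell}
W.~J. Mitchell, \emph{The sharp for the Chang model is small}, Arch. Math. Logic \textbf{56} (2017), 935--982; numbering as in arXiv:1705.00208.

\bibitem{Schindler}
R.~Schindler, \emph{The core model for almost linear iterations}, Ann. Pure Appl. Logic \textbf{116} (2002), 205--272.

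\bibitem{SILE}
R.~Schindler and J.~R. Steel, \emph{The self-iterability of $L[E]$}, J. Symbolic Logic \textbf{74} (2009), 751--779.

\bibitem{KR}
J.~R. Steel, \emph{Scales in $K(\mathbb{R})$}, Games, Scales, and Suslin Cardinals: The Cabal Seminar, Vol.~I, Lecture Notes in Logic 31, Cambridge Univ. Press, 2008.

\bibitem{DMT}
J.~R. Steel, \emph{The derived model theorem}, Logic Colloquium 2006, Lecture Notes in Logic 32, Cambridge Univ. Press, 2009.

\bibitem{Outline}
J.~R. Steel, \emph{An outline of inner model theory}, Handbook of Set Theory, Springer, 2010, 1595--1684.

\bibitem{DetGen}
W.~H. Woodin, \emph{Determinacy and generic absoluteness}, as cited in \cite{GS} and \cite{GMS}.

\bibitem{Zeman}
M.~Zeman, \emph{Inner models and large cardinals}, de Gruyter Series in Logic and its Applications 5, de Gruyter, 2002.

\end{thebibliography}

\end{document}
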